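\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\def\Rm{\mathbb R}
\def\Hm{\mathbb H}
\def\eps{\epsilon}
\def\la{\lambda}
\def\cN{\mathcal N}
\def\cR{\mathcal R}
\def\cP{\mathcal P}
\def\cL{\mathcal L}
\def\cS{\mathcal S}
\def\cG{\mathcal G}
\def\fp{\mathfrak p}
\DeclareMathOperator{\Op}{Op}
\newcommand{\tn}[1]{{\vert\kern-0.25ex\vert\kern-0.25ex\vert #1
  \vert\kern-0.25ex\vert\kern-0.25ex\vert}}

\begin{document}
\title{Splash singularities for the SQG and modified SQG patch equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that two smooth SQG patches on the plane can collide in finite time while
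their boundaries stay bounded in $C^q$, with $q$ arbitrarily large. For the modified
SQG equations with $\alpha\in(\frac16,\frac12)$ the same happens for every
$q<\frac1{1-2\alpha}$. Together with a theorem of Jeon and Zlato\v s, this shows
that for $\alpha\in(0,\frac12]$, a splash with bounded curvature is possible if and
only if $\alpha>\frac14$. The collision involves four boundary arcs, which is how
it avoids the known theorems excluding splashes of two arcs.
\end{abstract}

\section{Introduction}

The active scalar equations
\begin{equation}\label{sqg}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\psi,\qquad
\psi=(-\Delta)^{-1+\alpha}\omega
\end{equation}
on $\Rm^2$, with $\nabla^\perp=(\partial_y,-\partial_x)$, connect the 2D Euler
equation ($\alpha=0$) to the surface quasi-geostrophic (SQG) equation
($\alpha=\frac12$), a model of the formation of atmospheric fronts \cite{CMT}. The
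intermediate cases are known as modified SQG equations. A patch solution is one
for which $\omega$ is a linear combination of characteristic functions of moving
domains.

Smooth Euler patches remain smooth forever \cite{Ch,BC}. For $\alpha>0$, local
existence goes back to Rodrigo \cite{Ro} and Gancedo \cite{Ga}. Uniqueness of
bounded patches was proved by Kiselev, Yao, and Zlato\v s \cite{KYZ} for
$\alpha<\frac12$, and by C\'ordoba, C\'ordoba, and Gancedo \cite{CCG} for SQG.
According to \cite{KYZ}, a solution can only end by a loss of regularity of a
boundary, or by a touch of boundaries. Singularities were first obtained on the
half-plane, for small $\alpha$, by Kiselev, Ryzhik, Yao, and Zlato\v s \cite{KRYZ}
(see also \cite{GP,Zl}). On the plane they have been constructed for initially
touching patches and small $\alpha$ by Jeon and Zlato\v s \cite{JZ2}, and for
unbounded fronts and $\alpha\in(\frac78,1)$ by G\'omez-Serrano and Pasquariello
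\cite{GSP}. For smooth bounded patches with disjoint boundaries there is numerical
evidence \cite{CFMR,SD1,SD2}, in all of which the curvature blows up.

A touch of boundaries which stay regular is called a {\it splash}. Water waves do
splash \cite{CCFGG}, but the results on patches have pointed in the opposite
direction. Gancedo and Strain \cite{GS} proved that two arcs of an SQG patch
boundary cannot collide while their curvatures are bounded, and Kiselev and Luo
\cite{KL} sharpened and extended this. Jeon and Zlato\v s \cite{JZ1} observed that
these arguments leave open a simultaneous touch of three or more arcs. They excluded
all touches when $\alpha\le\frac14$ and the boundaries stay bounded in
$C^{1,2\alpha/(1-2\alpha)}$. (The same exponent appears in
\cite[Proposition 1.3]{KYZ}.) The case $\alpha>\frac14$, which includes SQG, was
left open.

In this paper we show that splashes do occur for all $\alpha\in(\frac14,\frac12]$.
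Let us first fix the notion of solution. We write $v\times v':=v_1v_2'-v_2v_1'$.

\begin{definition}
Let $\Omega_1(t),\dots,\Omega_n(t)$ be the interiors of pairwise disjoint simple
closed regular curves $z_i(\cdot,t)$ which are $C^\infty$ in $(s,t)$ for
$t\in[0,T)$. A combination $\omega$ of the $\chi_{\Omega_i(t)}$ with constant
non-zero coefficients is a smooth patch solution to \eqref{sqg} on $[0,T)$ if
\begin{equation}\label{contour}
\partial_sz_i\times\partial_tz_i=-\partial_s\big[\psi(z_i(s,t),t)\big]
\qquad\text{for each $i$.}
\end{equation}
Let $\|\Omega_i\|_{C^q}$ be the H\"older norm of order $q>1$ of a constant speed
parametrization of $\partial\Omega_i$. The solution has a $C^q$ splash at
$T<\infty$ if these norms are bounded on $[0,T)$, but the limiting curves as
$t\nearrow T$ fail to be simple and pairwise disjoint.
\end{definition}

Equation \eqref{contour} says that the boundaries move with the normal component of
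$u$. It is the normal component of the contour equation of \cite{Ga}, and for
$\alpha<\frac12$ it yields patch solutions in the sense of \cite{KYZ}. Our main
result is the following, where $\frac1{1-2\alpha}:=\infty$ for $\alpha=\frac12$.

\begin{theorem}\label{T.main}
Let $\alpha\in(\frac16,\frac12]$, let $p$ belong to the non-empty interval
\begin{equation}\label{prange}
\max\Big\{1,\frac{2-4\alpha}{1-\alpha+2\alpha^2}\Big\}<p<\frac1{1-2\alpha},
\end{equation}
and let $\nu:=1-(1-2\alpha)p$. There are $T>0$ and a smooth patch solution
$\omega=\chi_{\Omega(t)}-\chi_{\tilde\Omega(t)}$ to \eqref{sqg} on $[0,T)$, with
$\Omega(t)$ in the upper half-plane and $\tilde\Omega(t)$ its mirror image, which
has a $C^q$ splash at $T$ for every $q\in(1,p)$. The two patches meet at exactly
one point at time $T$, and
\[
C^{-1}(T-t)^{p/\nu}\le{\rm dist}\big(\Omega(t),\tilde\Omega(t)\big)
\le C(T-t)^{p/\nu}.
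\]
\end{theorem}

\begin{corollary}\label{C.main}
SQG patches can have $C^q$ splashes for every finite $q$. For
$\alpha\in(0,\frac12]$, a smooth patch solution with a $C^2$ splash exists if and
only if $\alpha>\frac14$.
\end{corollary}

{\it Remarks.} 1. Each of the two patches also pinches off at the point of touch,
so four arcs meet there. This is why there is no conflict with \cite{GS,KL}.

2. For $\alpha\in(\frac16,\frac14]$, the theorem shows that the H\"older exponent
in \cite{JZ1} cannot be lowered.

3. The proof gives bounded $H^n$ norms when $p>n-\frac12$. So for
$\alpha>\frac3{10}$, the touch alternative in the $H^3$ blow-up criterion of
\cite{KYZ} cannot be dropped.

4. The initial data are produced by a fixed point argument, and we make no claim of
stability. The lower bound on $\alpha$ is only used in Proposition
\ref{P.profile}. We do not know whether an SQG splash can be $C^q$ for all $q$ at
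once.

Let us describe the proof. Near the point of touch, each patch is a filament whose
thickness $\rho^p$ is much smaller than its horizontal scale $\rho$. Such filaments
approximately obey a system of two conservation laws with speeds of order
$\rho^{(1-2\alpha)p}$, hence with time scale $\rho^\nu$. We find a self-similar
solution of this system in which all the gaps close. (Blow-up driven by a
self-similar solution of a limiting equation is familiar from \cite{MRRS}.)

The difficulty is that the filaments are violently unstable (see \cite{SD1,HSZ}).
The limiting system is elliptic near their thinnest point, and one expects
perturbations to grow faster than any power of $(T-t)^{-1}$. We therefore never
solve an initial value problem, in the spirit of the constructions of vortex sheets
in \cite{DR,CO}. Instead we prove that the linearized equation has {\it some}
approximate solution obeying polynomial bounds. This follows by duality from a
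positive commutator estimate of the kind used for operators of mixed or real
principal type \cite{Fr,DH} and in local smoothing \cite{Ka}. The required
positivity comes from monotonicity of the linearized energy in the wave number. We
then conclude by a variant of the Nash--Moser method, related to \cite{Ho2}.

Section \ref{S.layer} treats the limiting system, and Section \ref{S.contour}
compares it with the contour equation. Section \ref{S.linear} contains the linear
theory, and the main results are proved in Section \ref{S.proof}.

\section{A self-similar solution of the thin layer system}\label{S.layer}

Throughout, $\beta:=2\alpha\in(\frac13,1]$, and $p,\nu$ are as in Theorem
\ref{T.main}. We put the splash at time $0$ and work with $t<0$.

\subsection{The thin layer system and its dispersion relation}

After rescaling time we have $\psi=G*\omega$, where
$G(\eta,y):=c_\beta(\eta^2+y^2)^{-\beta/2}$ and $c_\beta$ is such that
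$-\int_\Rm\partial_yG(\eta,y)d\eta=y^{-\beta}$ for $y>0$. Let
\[
G^\pm(\eta;y,y'):=G(\eta,y-y')\pm G(\eta,y+y'),
\]
so that $\psi(x,y)=\int_\Omega G^-(x-x';y,y')dx'dy'$ for
$\omega=\chi_\Omega-\chi_{\tilde\Omega}$. Fix $F$ with $F''(y)=y^{-\beta}$ and
$F(0)=0$. Then $\int G^-d\eta=F'(y+y')-F'(|y-y'|)$. If $\Omega$ is a strip
$\{y_1<y<y_2\}$ with $y_1>0$, and
\[
w:=y_2-y_1,\qquad h:=y_1+y_2,\qquad r:=w/h\in(0,1),
\]
then the values of $\psi$ on its two edges are
\[
\Psi^0_1=F(h)-F(h-w)-F(w),\qquad \Psi_2^0=F(h+w)-F(h)-F(w).
\]
Inserting these in \eqref{contour} gives the {\it thin layer system}
\begin{equation}\label{layer}
\partial_ty_j+\partial_x\Psi_j^0(y_1,y_2)=0\qquad(j=1,2).
\end{equation}
We use both $(y_1,y_2)$ and $(w,h)$ as coordinates. They differ by a multiple of an
orthogonal map, so symmetry and positivity of matrices mean the same in both.
Indices $j,l$ will refer to the former, and displayed arrays to the latter. The
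Jacobian of $\Psi^0$ is
\[
A=\begin{pmatrix}U&-B\\-D&U\end{pmatrix},\qquad
\begin{aligned}
U&=F'(h+w)-F'(h-w),\\ B&=2F'(h)-F'(h+w)-F'(h-w),\\ D&=2F'(w)-F'(h+w)-F'(h-w).
\end{aligned}
\]
Since $F'$ is increasing and strictly concave, we have
\begin{equation}\label{UBD}
U>B>\max\{D,0\}.
\end{equation}
Also, $h^{\beta-1}D$ is a function of $r$ with positive derivative, and it vanishes
at one point $r_c\in(0,1)$. So \eqref{layer} is elliptic for $r<r_c$ and hyperbolic
for $r>r_c$.

Let $\eps_j:=(-1)^j$ and $\sigma_{jl}:=\eps_j\delta_{jl}$, so that
$\sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. We will see
that perturbations of the strip with wave number $k$ satisfy
$\partial_tv=ik\sigma Q(k)v$, where
\begin{equation}\label{Q}
Q(k)_{jl}:=-(\sigma A)_{jl}+\eps_j\eps_l\int_\Rm G^-(\eta;y_j,y_l)(1-\cos k\eta)d\eta,
\qquad Q(k)=:\begin{pmatrix}D_k&-U_k\\-U_k&B_k\end{pmatrix}.
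\end{equation}
The eigenvalues of $\sigma Q(k)$ are $-U_k\pm\sqrt{B_kD_k}$.

\begin{lemma}\label{L.symbol}
There is a continuous $k_0(w,h)\ge0$ such that $\sigma Q(k)$ has real eigenvalues
precisely when $|k|\ge k_0$. There are also $r_1\in(0,r_c)$ and a continuous
$c(w,h)\ge0$, homogeneous of degree $1-\beta$ and vanishing for $r\le r_1$, such
that
\[
P:=\partial_k(kQ)+c\sigma
\]
is positive definite for $|k|\ge k_0$, except when $k=D=0$, in which case
$P=\left(\begin{smallmatrix}0&0\\0&B\end{smallmatrix}\right)$. For large $|k|$, and
locally uniformly in $(w,h)$, the matrices $\partial_wQ,\partial_hQ$ are bounded,
and $P$ is comparable to the identity if $\beta<1$, and to $\log|k|$ times the
identity if $\beta=1$.
\end{lemma}

\begin{proof}
Let $k>0$. The Fourier transform of $G$ is a positive multiple of
$(k^2+n^2)^{\beta/2-1}$, so
\begin{equation}\label{mono}
\langle k\partial_kQ\,v,v\rangle=C_\beta\int_0^\infty k^2(k^2+n^2)^{\frac\beta2-2}
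|v_2\sin ny_2-v_1\sin ny_1|^2dn,\qquad C_\beta>0.
\end{equation}
Hence $\partial_kQ$ is positive definite, and $k\partial_kQ\lesssim k^{\beta-1}$.
When $k\min\{w,y_1\}$ is bounded below, we also have
$k\partial_kQ\gtrsim k^{\beta-1}$. Indeed, integrate only over $n\in[0,Ck]$ with $C$
large, where the oscillating terms in the square are negligible.

In particular, $B_k\ge B>0$ and $D_k$ is strictly increasing. From \eqref{Q} we
also get
\[
D_k=B_k-2\int G^-(\eta;y_1,y_2)\cos k\eta\,d\eta,\quad
U_k=U-\int\big[G(\eta,2y_1)-G(\eta,2y_2)\big]\frac{1-\cos k\eta}2d\eta.
\]
Thus $D_k>0$ for large $k$, and $k_0:=\min\{k\ge0:D_k\ge0\}$ has the stated
property. The last bracket is positive with integral $U$, so $0\le U_k\le U$. With
$c_*:=U_{k_0}$ we have
\begin{equation}\label{Pstar}
\partial_k(kQ)+c_*\sigma=\begin{pmatrix}D_{k_0}&0\\0&B_{k_0}\end{pmatrix}
+\big[Q(k)-Q(k_0)\big]+k\partial_kQ .
\end{equation}
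This proves the claims about $P$ with $c_*$ in place of $c$. The bounds on
$\partial_wQ,\partial_hQ$ are clear from \eqref{Q}.

It remains to modify $c_*$ for small $r$. As $r\to0$ with $\zeta=kw>0$ fixed,
\[
w^{\beta-1}D_k\to\int[G(\eta,0)-G(\eta,1)](1-\cos\zeta\eta)d\eta
-2\int G(\eta,1)\cos\zeta\eta\,d\eta .
\]
Here we used that $B$ and the mirror terms in $B_k$ are $O(w^2h^{-1-\beta})$, and
that the last (improper) integral decays exponentially as $\zeta\to\infty$. That
integral tends to $+\infty$ as $\zeta\to0$. So the limit is negative for small
$\zeta$ and positive for large $\zeta$, and $k_0w\asymp1$ for small $r$. For
$k\ge k_0$, the matrix \eqref{Pstar} is then bounded below by a multiple of
\[
k^{\beta-1}+\int_{k_0}^kn^{\beta-2}dn\ge k_0^{\beta-1}\gtrsim w^{1-\beta},
\]
while $c_*\le U\lesssim r^\beta w^{1-\beta}$. For small $r$ we can therefore replace
$c_*$ by any number in $[0,c_*]$, and we let $c$ be $c_*$ times a cutoff in $r$.
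\end{proof}

\subsection{The profile}

Let $\Hm:=\{(x,t):t\le0\}\setminus\{(0,0)\}$. A function on $\Hm$ has {\it degree}
$d$ if it gets multiplied by $R^d$ under $(x,t)\mapsto(Rx,R^\nu t)$. Fix a smooth
$\rho>0$ of degree $1$, so that $\rho\asymp|x|+|t|^{1/\nu}$. Fix also an angle
$\vartheta\in[0,1]$ of degree $0$, increasing in $x$, such that
$(\log\rho,\vartheta)$ are smooth coordinates on $\Hm$.

\begin{proposition}\label{P.profile}
System \eqref{layer} has a solution $0<\varphi_1<\varphi_2$ of degree $p$, smooth on
$\Hm$, such that
\begin{enumerate}[(a)]
\item $r<r_1$ for $x\le0$;
\item $\partial_t\vartheta+(\partial_x\vartheta)A$ is invertible on $\Hm$;
\item $x>0$ and $\partial_xD>0$ at every zero of $D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider $(w,h)$ at $t=-1$ as functions of $\xi=x$. For solutions of degree $p$,
\eqref{layer} becomes $(\xi+\nu A)(w,h)'=p(w,h)$. With $\zeta:=\xi+\nu U$ and
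$\Delta:=\zeta^2-\nu^2BD$, this is
\begin{equation}\label{ode}
\frac{w'}w=p\,\frac{\zeta+\nu B/r}\Delta,\qquad
\frac{h'}h=p\,\frac{\zeta+\nu Dr}\Delta,\qquad\text{so}\qquad
r'=p\nu\,\frac{B-Dr^2}\Delta .
\end{equation}
We take $h(0)=1$ and $w(0)=r_0$, with $r_0<r_1$ small. By \eqref{UBD} we have
$r'>0$ as long as $\Delta>0$. The solution exists on some interval
$[-\xi_0,\xi_0]$.

\smallskip\noindent{\bf Step 1: $\xi>0$.} Here $\Delta>0$ by \eqref{UBD}. Let $g$ be
$y_1$ or $w$, and write its flux ($\Psi_1^0$ or $\Psi_2^0-\Psi_1^0$) as $gU_g$. From
$F''=y^{-\beta}$ we get $0<U_g\lesssim h^{1-\beta}(1+\log\frac hg)$. The function
$m_g:=g(\xi+\nu U_g)$ satisfies $m_g'=(p+1)g$, that is,
\begin{equation}\label{mg}
(\log m_g)'=\frac{p+1}{\xi+\nu U_g}.
\end{equation}
For $\xi\ge\xi_0$ this gives $g\lesssim\xi^p$, and then $m_g\ge m_g(0)>0$ gives
$g\gtrsim\xi^{-C}$. Hence the solution exists for all $\xi>0$, and
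$U_g=O(\xi^{1-\nu}\log\xi)$ at infinity. Now \eqref{mg} shows that $\xi^{-p}g$ has a
finite positive limit.

\smallskip\noindent{\bf Step 2: $\xi<0$.} Here $r\le r_0$, so $D<0$ and $\Delta>0$.
Let $g:=wh^{-\beta}$. As $r\to0$,
\begin{equation}\label{smallr}
\frac Ug\to2,\qquad\frac B{rg}\to\beta,\qquad
-\frac{Dr}g\to\frac2{1-\beta}\in(2,\infty].
\end{equation}
The lower bound in \eqref{prange} implies
$p(\beta+\frac{2\beta}{1-\beta})>2(1+\nu)$. Hence
\[
Y:=p(B/r-\beta Dr)-(1+\nu)U\ge0
\]
if $r_0$ is small. Using \eqref{ode} and $(1-\beta)p=1-\nu$, we compute
\[
\frac{d\log(|\xi|/g)}{d\log|\xi|}
=\frac\nu\Delta\big(\xi^2+\nu U^2-\nu BD+|\xi|Y\big)\ge\nu .
\]
Therefore $g\lesssim|\xi|^{1-\nu}$ for $\xi\le-\xi_0$. By \eqref{smallr} the same
bound holds for $U$, $B/r$, and $|D|r$ (if $\beta=1$, then $\nu=1$ and
$|D|r\lesssim r\log\frac1r$). We also have $\Delta\gtrsim\xi^2$, because
$B|D|\gtrsim U^2$. So $w'/w$ and $h'/h$ both equal $p/\xi+O(|\xi|^{-1-\nu})$. Hence
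the solution exists for all $\xi<0$, and $|\xi|^{-p}w$, $|\xi|^{-p}h$ have finite
positive limits.

\smallskip\noindent{\bf Step 3: $t=0$.} For $\pm x>0$ write
$(w,h)=|x|^pH_\pm(\tau)$ with $\tau:=t|x|^{-\nu}$. Then
$H_\pm'\pm A(H_\pm)(pH_\pm-\nu\tau H_\pm')=0$. This ODE is regular at $\tau=0$, and
$H_\pm$ has a limit in $\{0<w<h\}$ there, so the solution is smooth on $\Hm$. Claim
(a) is clear. Claim (b) is $\Delta\ne0$ for $t<0$, and it holds at $t=0$ because
$\partial_x\vartheta=0$ there. Claim (c) follows from $r'>0$, provided
$r(+\infty)\ne r_c$. But $r(+\infty)$ determines $H_+$ up to the scaling
$H_+\mapsto RH_+(R^{1-\beta}\,\cdot)$, so it determines $r_0$. We thus only need to
avoid one value of $r_0$.
\end{proof}

From now on $A,Q,P,c$ are evaluated along this solution. We let
\[
\hat k:=|k|\rho^p,\qquad
\varpi:=1\ \text{ if }\beta<1,\qquad \varpi:=\log(2+\hat k)\ \text{ if }\beta=1.
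\]
The matrices $Q$, $P$, and $\rho\,\partial_xQ$ are $\rho^{1-\nu}$ times continuous
functions of $(\vartheta,\hat k)\in[0,1]\times[0,\infty)$. We call an eigenvector
{\it neutral} if its eigenvalue is real.

\begin{lemma}\label{L.escape}
There are $\gamma\ge2$, $k_1,c_0>0$, and a smooth $X$ of degree $1$ with
$\partial_xX>0$, such that the following holds with $P$ defined by
$c:=-\partial_tX/\partial_xX$. Let $H$ be either
\[
\gamma'P+\frac X{\partial_xX}\partial_xQ\ \text{ with }\
\gamma'\in[\tfrac\gamma2,\gamma+1],\qquad\text{or}\qquad
P\ \text{ at a point where }|X|\le c_0\rho .
\]
Then $H\ge c_0\rho^{1-\nu}\varpi$ if $\hat k\ge k_1$, and
$\langle He,e\rangle\ge c_0\rho^{1-\nu}|e|^2$ for all neutral eigenvectors $e$ of
$\sigma Q$.
\end{lemma}

\begin{proof}
We can assume $\rho=1$. First use $c$ from Lemma \ref{L.symbol}, and put
$X^\flat:=x+\nu c|t|$ in place of $X/\partial_xX$. For large $k_1$ and $\gamma$, the
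claim for $\hat k\ge k_1$ follows from that lemma. Triples $(\vartheta,\hat k,e)$
with $\hat k\le k_1$ and $e$ a unit neutral eigenvector form a compact set. On it
$\langle Pe,e\rangle\ge0$, with equality only when $k=D=0$ and $e$ is a multiple of
$(1,0)$. At such points we have $x>0$ and
$\langle X^\flat\partial_xQe,e\rangle=X^\flat\partial_xD>0$, by Proposition
\ref{P.profile}(c). So all the claims hold if $\gamma$ is large. With $\gamma$
fixed, they persist when $h^{\beta-1}c\ge0$ is replaced by a uniformly close smooth
non-negative function of $r$ which vanishes for $r\le r_1$.

It remains to solve $\partial_tX+c\,\partial_xX=0$, with $X=x$ for $x\le0$. For $x>0$
write $X=xg(\tau)$ and $c=x^{1-\nu}\hat c(\tau)$, where $\tau=tx^{-\nu}\le0$. Then
$(1-\nu\tau\hat c)g'+\hat cg=0$, and $\hat c=0$ near $-\infty$, where we take $g=1$.
The solution is smooth and positive, and $X/\partial_xX=X^\flat$.
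\end{proof}

\subsection{Solvability of the linearized thin layer system}

The next lemma, a standard theorem of the alternative, says that positivity only has
to be checked on neutral eigenvectors.

\begin{lemma}\label{L.alg}
Let $Y$ and $H=H^*$ be continuous matrix functions on a compact box. If
$\langle He,e\rangle>0$ for all neutral eigenvectors $e$ of $Y$, then there is a
smooth Hermitian $M$ with $H+i(MY-Y^*M)>0$. It can be chosen to vanish near a given
closed set on which $H>0$.
\end{lemma}

\begin{proof}
The inequality is open, and convex in $M$, so by a partition of unity it suffices to
consider one point. If no $M$ exists, then separation of convex sets yields a
non-zero $R\ge0$ with ${\rm tr}(HR)\le0$ and $YR=RY^*$. The range of $R$ is then
invariant under $Y$, and $R^{-1/2}YR^{1/2}$ is Hermitian on it. If $f_i$ form an
orthonormal eigenbasis of the latter, then $e_i:=R^{1/2}f_i$ are neutral
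eigenvectors of $Y$ and $R=\sum e_ie_i^*$. Hence ${\rm tr}(HR)>0$, a contradiction.
\end{proof}

Let $L_0v:=\partial_tv+\partial_x(Av)$.

\begin{lemma}\label{L.R0}
For each $\mu\in\Rm$, the operator $L_0$ has a linear right inverse $R_0$ on $\Hm$
such that $v=R_0g$ satisfies, for all $j\ge0$,
\[
\|\rho^{j-\mu-\nu}\partial_x^jv\|_{L^2(\Hm)}+
\|\rho^{j-\mu}\partial_x^j\partial_tv\|_{L^2(\Hm)}
\le C_j\sum_{i\le j+1}\|\rho^{i-\mu}\partial_x^ig\|_{L^2(\Hm)}.
\]
\end{lemma}

\begin{proof}
Split $g$ dyadically in $\rho$, rescale each piece to $\rho\asymp1$, and extend it by
zero (and $A$ smoothly) to $t>0$. Since $L_0$ is elliptic near the covectors
$\pm dt$, there is a properly supported pseudodifferential operator $R_1$ of order
$-1$ such that $1-L_0R_1$ is smoothing in a conic neighborhood of them. Then
$\|\partial_x^jR_1g\|_{H^1}+\|g-L_0R_1g\|_{H^j}\lesssim
\sum_{i\le j}\|\partial_x^ig\|_{L^2}$. After summing the pieces, it remains to find a
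right inverse which is bounded on all the isotropic Sobolev spaces in
$(\log\rho,\vartheta)$, with a fixed power of $\rho$ as weight.

Conjugate $\rho^\nu L_0$ by this weight and take the Fourier transform in $\log\rho$,
with dual variable $n$. By Proposition \ref{P.profile}(b), we obtain an invertible
matrix times
\[
\partial_\vartheta+inY(\vartheta)+Y_0(\vartheta),\qquad\vartheta\in[0,1].
\]
Here $Y$ is a real non-degenerate M\"obius function of $A|_{\rho=1}$, so
$Y=g_1+g_2A$ with real $g_1$ and $g_2\ne0$. It suffices to find right inverses which
are bounded on $L^2(0,1)$ uniformly in $n$. Indeed, the one of minimal norm then
defines a Fourier multiplier, which commutes with $\partial_{\log\rho}$, and
$\vartheta$-derivatives are recovered from the equation. For bounded $n$ we solve an
initial value problem. For large $|n|$ it is enough, by duality, to prove
\begin{equation}\label{adjode}
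\|f\|_{L^2}\lesssim\|f'+inY^*f-Y_0^*f\|_{L^2}\qquad\text{for }f\in C_c^\infty(0,1).
\end{equation}

Let $M_0:=e^{K\vartheta}\left(\begin{smallmatrix}B&0\\0&D\end{smallmatrix}\right)$,
so that $M_0Y^*=YM_0$, and let $H:=M_0'+M_0Y_0^*+Y_0M_0$. Neutral eigenvectors $e$ of
$Y^*$ exist only where $D\ge0$. Where $D>0$ we have $M_0>0$. Where $D=0$ we can take
$e=(0,1)$, so $M_0e=0$ and
$\langle He,e\rangle=e^{K\vartheta}\partial_\vartheta D>0$. By compactness, $H$ is
positive on all neutral eigenvectors if $K$ is large. Take $M$ from Lemma \ref{L.alg}
for $Y^*$ and $H$. Integrating $\partial_\vartheta\langle(M_0-n^{-1}M)f,f\rangle$ over
$(0,1)$ now yields \eqref{adjode} for large $|n|$.
\end{proof}

\section{Estimates for the contour equation near the profile}\label{S.contour}

Let $\Gamma$ be a circle with arc-length coordinate $s$, containing disjoint arcs
$I_1,I_2$. Each arc carries a coordinate $x\in[-4,4]$, with $dx=ds$ on $I_1$ and
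$dx=-ds$ on $I_2$. Let $z^0(s,t):=(x,\varphi_j(x,t))$ on $I_j$. We complete this to a
counter-clockwise curve by two simple caps in $\{|x|>4,\ y>0\}$, smoothly in $(s,t)$
for $t\in[-T_1,0]$. The constant $T_1>0$ will be decreased several times. Let $e(s)$
be a smooth vector field transversal to these curves, with $e=(0,\eps_j)$ on $I_j$.
We identify a function $v$ on $I_1\cup I_2$ with the pair $v_j:=\eps_jv|_{I_j}$, and
extend $\rho$ from the arcs to a smooth positive function on the rest of
$\Gamma\times[-T_1,0]$.

We look for $\partial\Omega(t)$ in the form $z=z^0+ve$, so its two arcs are the graphs
of $y_j=\varphi_j+v_j$. We do this in a frame moving horizontally with the velocity
\[
u_0(t):=2\beta c_\beta\int_{\Omega(t)}y\,(x^2+y^2+|t|^{2/\nu})^{-1-\beta/2}dxdy,
\]
the integral being taken in that frame. This removes the drift induced by the distant
parts of the patches. With $\Psi:=(\psi-u_0y)\circ z$, equation \eqref{contour} becomes
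\begin{equation}\label{eqv}
\partial_tv+\cN(v)=0,\qquad
\cN(v):=\frac{\partial_s\Psi+\partial_sz\times\partial_tz^0}{\partial_sz\times e}.
\end{equation}
On the arcs we have $\cN(v)=\partial_x[\Psi-\Psi^0(\varphi)]$. Let $\chi$ be a smooth
even cutoff, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$, and define $\cR$ by
\[
\cN(v)=\chi(x)\partial_x(Av)+\cR(v),
\]
where the first term is zero off the arcs.

Fix $\kappa>0$ with $2\kappa<\min\{p-1,\nu\}$. A {\it scale} is a function
$\ell=(\la'/\rho+\la''\rho^\gamma)^{-1}$ with $\la'\ge1$, $\la''\ge0$, and $\gamma$
from Lemma \ref{L.escape}. Given constants $a_j$, we say that $v$ is
{\it $\ell$-admissible} if
\[
|\partial_s^jv|\le\eps_*\rho^{p+\kappa-j}\quad(j\le3),\qquad
|\partial_s^jv|\le a_j\rho^{p+\kappa-3}\ell^{3-j}\quad(j>3).
\]
Here $\eps_*$ is a constant so small that $y_1\asymp y_2-y_1\asymp\rho^p$, and that
away from $x=0$ the curve $z$ is uniformly simple and transversal to $e$. In this
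section the time is fixed.

\begin{lemma}\label{L.R}
If $v,v',v''$ are $\ell$-admissible, then each of the functions $f=\cR(v)$,
$\cR'(v)v'$, $\cR''(v)[v',v'']$ satisfies
\[
|\partial_s^jf|\le C_j\rho^{p-\nu+2\kappa}\ell^{-j}\qquad(j\ge0).
\]
The $C_j$ are independent of $\ell$ and $t$, and only involve the $a_i$ with
$i\le j+3$.
\end{lemma}

\begin{proof}
We consider the family $v+\tau_1v'+\tau_2v''$. All $O$-bounds below are understood to
persist under $\partial_{\tau_1}$, $\partial_{\tau_2}$, one derivative
$\rho\partial_x$, and any number of further derivatives $\ell\partial_x$. By
homogeneity,
$\Psi^0(\varphi+v)-\Psi^0(\varphi)-Av=O(\rho^{p+1-\nu+2\kappa})$. So for $|x|\le2$ we
need to prove
\begin{equation}\label{goal}
\Psi_j-\Psi^0_j(y_1,y_2)=O(\rho^{p+1-\nu+2\kappa}).
\end{equation}
Split the integral over $\Omega$ defining $\psi$ as $\psi^{near}+\psi^{far}$, using the
symmetric cutoff
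\[
\chi^\sharp(x,x'):=\chi\Big(\frac{x-x'}{\delta_0\,\rho(\frac{x+x'}2,t)}\Big),
\]
with a small constant $\delta_0$. If $\rho':=\rho(x',t)$, then $\rho'\asymp\rho$ on the
support of $\chi^\sharp$, and $|x-x'|\gtrsim\rho+\rho'$ on that of $1-\chi^\sharp$.

\smallskip\noindent{\bf Step 1: The near part.} With $y^\tau:=(1-\tau)y_1+\tau y_2$,
\[
\psi^{near}(x,y_j(x))=\int_0^1\!\!\int\chi^\sharp(x,x-\eta)\,w(x-\eta)\,
G^-\big(\eta;y_j(x),y^\tau(x-\eta)\big)d\eta d\tau .
\]
Let $Y:=y_j(x)-y^\tau(x)$, which is $-\tau w(x)$ or $(1-\tau)w(x)$, and let
\[
\cG(\eta,Y):=(|\eta|+|Y|)^{-\beta}(1+|\eta|\rho^{-p})^{-2}.
\]
Replace $x-\eta$ by $x-\tau'\eta$ in $w$ and $y^\tau$, with $\tau'\in[0,1]$. Then, with
derivatives taken at fixed $\eta$,
\begin{equation}\label{ker}
G^-=O(\cG),\qquad \partial_{\tau'}G^-=O\big((\rho^{p-1}+|\eta|/\rho)\,\cG\big).
\end{equation}
To see this, note that $y^\tau(x-\tau'\eta)=y^\tau(x)+O(\rho^{p-1})\eta$. For
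$|\eta|\le\rho^p$ we estimate the two terms of $G^-$ separately, using
$\eta^2+(Y+O(1)\eta)^2\asymp\eta^2+Y^2$. For $|\eta|\ge\rho^p$ we use that
$G^-(\eta;y,y')$ is $yy'|\eta|^{-2-\beta}$ times a smooth function of
$(y/\eta,y'/\eta)$.

Setting $\tau'=0$ and then dropping $\chi^\sharp$ turns the integral into
$\Psi_j^0(y_1,y_2)$. Since $\partial_{\tau'}w=O(\rho^{p-1}|\eta|)$ and
$1-\chi^\sharp=O(|\eta|/\rho)$, the error is of the order of
\[
\rho^p\int_0^1\!\!\int(\rho^{p-1}+|\eta|/\rho)\,\cG\,d\eta d\tau
\lesssim\rho^{p+1-\nu}\rho^{p-1}.
\]

\noindent{\bf Step 2: The far part.} We compare $y^{-1}\psi^{far}$ with $u_0$. Both are
integrals over $\Omega$, which we parametrize by $(x',\tau)$ in $|x'|\le4$, and by a map
depending affinely on $v$ in the caps. The region $\rho'\le C\rho$ contributes
$O(\rho^{2p-1-\beta})$ to each of them. Elsewhere their integrands differ by
$O(\rho y'(\rho')^{-3-\beta})$, where $\rho'\asymp1$ in the caps. This contributes at
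most a multiple of $\rho^{2p-1-\beta}+\rho(1+|\log\rho|)$. As
$2p-1-\beta=1-\nu+(1+\beta)(p-1)$, we obtain at $y=y_j(x)$
\begin{equation}\label{far}
y^{-1}\psi^{far}-u_0=O(\rho^{1-\nu+2\kappa}),\qquad\text{and likewise}\qquad
\partial_y\psi^{far}-u_0=O(\rho^{1-\nu+2\kappa}).
\end{equation}
This proves \eqref{goal}. The same computation shows that $u_0$ is bounded.

\smallskip\noindent{\bf Step 3: The rest of $\Gamma$.} Here $\rho\asymp1$, and the
mirror patch is at a distance $\gtrsim1$. The contribution of $\Omega$ to $\psi(z(s))$ is
\begin{equation}\label{oint}
\frac{c_\beta}{2-\beta}\int_\Gamma
\frac{(z(s')-z(s))\times\partial_sz(s')}{|z(s')-z(s)|^\beta}ds'.
\end{equation}
For small $\eta=s-s'$, the integrand is $\eta|\eta|^{-\beta}$ times a smooth function of
$\partial_sz(s')$ and of the average of $\partial_sz$ between $s'$ and $s$. We
differentiate it at fixed $\eta$. For other $s'$ the denominator is bounded below, and
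derivatives only fall on $z(s)$ and on a cutoff. The claim follows.
\end{proof}

Next we describe $\cN'(V)$ at high frequencies. We denote by $\Op$ the Weyl
quantization.

\begin{lemma}\label{L.lin}
Let $\la\ge2$ and let $V$ be $\rho\la^{-1/200}$-admissible. Then $\cN'(V)$ is the sum of
a scalar operator $\Op(i\fp+\fp_0)$ on $\Gamma$ with $\fp$ real, of pseudodifferential
operators coupling $I_1$ and $I_2$ whose symbols are supported in $|x|\le2$, and of an
integral operator. The $j$-th $s'$-derivative of the kernel of the latter is bounded by
$C_j(\rho\rho')^{-C}(\la^{1/200}/\rho')^j$. For $|k|\rho\ge1$ we have the following.
\begin{enumerate}[(a)]
\item Applying $(\rho\partial_s)^i(k\partial_k)^n$ to any of these symbols gives
$O(\la^{(i+n)/200}|k|\rho^{1-\nu}\varpi)$. For the coupling symbols there is an extra
factor $O(\la^{-\infty})$ where $\hat k\ge\la^{1/2}$.
\item $|\partial_k\fp|\lesssim\rho^{1-\nu}\varpi$ and
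$|k|^{-1}|\partial_s\fp|+|\fp_0|\lesssim\rho^{-\nu}(1+\rho^\kappa\varpi)$.
\item For $|x|\le\frac12$, the scalar and coupling operators add up to
$-\sigma\partial_x\Op(\tilde Q)$, where $\tilde Q$ is Hermitian and
$|(\rho\partial_x)^i(k\partial_k)^n(\tilde Q-Q)|\lesssim\rho^{1-\nu+\kappa}\varpi$ for
$i+n\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Now $y_j=\varphi_j+V_j$. Let $G^\pm_{jl}(x,x'):=G^\pm(x-x';y_j(x),y_l(x'))$. Since
$\partial_yG^-=-\partial_{y'}G^+$, the variation of $\Psi_j$ in the direction $v$ is, for
$|x|\le2$,
\begin{equation}\label{var}
\sum_l\eps_l\int\chi^\sharp\big[G^-_{jl}v_l(x')-G^+_{jl}v_j(x)\big]dx'
+(\partial_y\psi^{far}-u_0)v_j(x),
\end{equation}
plus the terms coming from the variation of $\Omega$ in $\psi^{far}$ and $u_0$. The
latter go into the integral operator. We write \eqref{var} as $-\sigma\Op(\tilde Q)v$.
Then $\tilde Q$ is Hermitian because $G^-_{jl}(x,x')=G^-_{lj}(x',x)$. Apart from the
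term controlled by \eqref{far}, $-\eps_j\tilde Q_{jl}$ equals
\[
\int\Big[\eps_l(\chi^\sharp G^-_{jl})(x+\tfrac\eta2,x-\tfrac\eta2)e^{-ik\eta}
-\delta_{jl}\big(\chi^\sharp(G^+_{j2}-G^+_{j1})\big)(x,x-\eta)\Big]d\eta .
\]
If we drop $\chi^\sharp$ and replace all the heights by $\varphi_1(x),\varphi_2(x)$, we
get $-\eps_jQ_{jl}$. The operator $k\partial_k$ acts on the first kernel as
$-\partial_\eta\eta$. As in \eqref{ker}, applying
$(\rho\partial_x)^i(\eta\partial_\eta)^n$ to either kernel gives
$O(\la^{(i+n)/200}\cG(\eta,0))$. For $i+n\le1$, the above replacement changes the result
by $O((\rho^\kappa+|\eta|/\rho)\cG(\eta,0))$.

For $\beta<1$, integration in $\eta$ now gives the first part of (a), and (c). For
$\beta=1$ and $j=l$, the two kernels have the same singular part $\eps_jb(x)|\eta|^{-1}$,
where $b=c_1(1+(\partial_xy_j)^2)^{-1/2}=c_1+O(\rho^\kappa)$. We then split off
\[
\eps_jb(x)\int\chi(\eta\rho^{-p})\frac{e^{-ik\eta}-1}{|\eta|}d\eta .
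\]
This integral is $O(\varpi)$, with bounded $\rho\partial_x$ and $k\partial_k$
derivatives, and what remains is absolutely integrable and is estimated as before. For
$j\neq l$ the kernel is smooth in $\eta$ on the scale $\rho^p\la^{-1/200}$, which gives
the second part of (a). We cut the coupling symbols off by $\chi(x)$, and put the
remainders, whose kernels are smooth, into the integral operator. Claim (b) follows from
the estimate in (c) and $|\partial_xQ|\lesssim\rho^{-\nu}$.

On the rest of $\Gamma$, the variation of \eqref{oint} is, after an integration by parts,
\[
\int_\Gamma G(z(s)-z(s'))\,\big[(ve)(s')-(ve)(s)\big]\times\partial_sz(s')\,ds'.
\]
We cut the kernel multiplying $v(s')$ by $\chi^\sharp(s,s')$. Near the diagonal it is
$|\eta|^{-\beta}b(s,\eta)$, with $b$ real and bounded in $C^2$. So the above estimates
apply with $\rho\asymp1$. The imaginary part of the symbol comes from the part of $b$
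which is odd in $\eta$, and one integration by parts shows that it is $O(|k|^{-1})$. The
factor $(\partial_sz\times e)^{-1}$ can be moved into $b$ at the cost of a contribution to
$\fp_0$. The remaining terms from \eqref{eqv} are a real first order differential operator
and operators with smooth kernels. This gives (a) and (b) there.
\end{proof}

\section{Approximate solvability of the linearized equation}\label{S.linear}

Let us fix the constants
\[
N:=1+\frac{6(\gamma+1)}\kappa,\qquad\theta:=\frac1{10^4N},\qquad
\mu:=p+\kappa+\frac{1-\nu}2 .
\]
For $\la\ge2$ we let $\la^{(i)}:=\la^{(1+\theta)^i}$ and
\[
\ell_\la:=(\la/\rho+\la^N\rho^\gamma)^{-1},\qquad\rho_\la:=\la^{-6/\kappa}.
\]
The two terms in $1/\ell_\la$ are equal at $\rho=\rho_\la$. On $\Gamma\times(-T,0)$,
where $T\le T_1$, we measure sources and solutions by
\begin{align*}
\|g\|_{\la,j}&:=\|\rho^{-\mu}\ell_\la^j\partial_s^jg\|_{L^2},\\
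\tn v_{\la,j}&:=\|\rho^{-\mu-\nu}\ell_\la^j\partial_s^jv\|_{L^2}+\|\partial_tv\|_{\la,j}
+\|\rho^{-p-\kappa}\ell_\la^j\partial_s^jv\|_{L^\infty}.
\end{align*}
We omit $\la$ when $j=0$. The set $\{\rho\le R\}$ has measure $O(R^{1+\nu})$. Hence the
bound $\rho^{p-\nu+2\kappa}$ from Lemma \ref{L.R} has $\|\cdot\|_0$-norm $O(R^\kappa)$ on
that set, and its total norm tends to $0$ with $T$.

Let $\chi_R$ be a dyadic partition of unity in $\rho$, and let $\tilde\chi_R$ be similar
cutoffs with $\tilde\chi_R\chi_R=\chi_R$. The smoothing operators
$\cS_\la g:=\sum_R\tilde\chi_R\,\chi(i\ell_\la(R)\partial_s)(\chi_Rg)$ satisfy, for
$\la'\le\la$ and all $j,n$,
\begin{equation}\label{smooth}
\|\cS_\la g\|_{\la,j}\le a_j\|g\|_0,\qquad
\|g-\cS_\la g\|_{\la',j}\le C_{j,n}(\la'/\la)^n\max_{i\le j+n}\|g\|_{\la',i},
\end{equation}
and the same holds for $\tn\cdot$. These $a_j$ are from now on the constants in the
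definition of admissibility. Consider the operator
\[
L:=\partial_t+\cN'(V),\qquad\text{with $V(\cdot,t)$ being
$\rho\la^{-1/200}$-admissible for $t\in(-T,0)$.}
\]
By Lemma \ref{L.R} we can fix $b_j\ge a_j$ such that the functions $f$ from that lemma,
with $\ell=\ell_\la$, satisfy $\|f\|_{\la,j}\le b_j$, and such that
\begin{equation}\label{crude}
\|L\cS_{\la^{(3)}}v\|_{\la^{(3)},j}\le b_j\la^{4N}\tn v_0 .
\end{equation}
The main result of this section says that $Lv=g$ can be solved up to two errors. One has
a lower frequency than $g$, and the other is very small.

\begin{proposition}\label{P.lin}
If $T_1$ is small enough, then for each large enough integer $m$ there is $\la(m)$ with
the following property. Let $\la\ge\la(m)$, $T\le T_1$, let $L$ be as above, and let
$\|g\|_{\la,j}\le b_j$ for all $j$. Then there are $v,e^-,e^+$ such that $Lv=g+e^-+e^+$
and, for all $j$,
\[
\tn v_{\la^{(3)},j}\le a_j\la^{\theta m/2},\qquad
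\|e^-\|_{\la^{(-1)},j}\le b_j\la^{\theta m/2},\qquad
\|e^+\|_{\la^{(4)},j}\le b_j\la^{-m}.
\]
If $T$ is small enough depending on $\la$ and $m$, then we can take $e^-=0$.
\end{proposition}

\subsection{An a priori estimate for the adjoint}

We extend $V$ by zero to $(-T_1,0)$; no time regularity of $V$ will be used. Define
$\rho_*$ by $\la^N\rho_*^{\gamma+1}=\la^{1/2}$, and let $\tilde\rho\asymp\rho+\rho_*$ be a
smooth function of $\rho$ which is constant for $\rho\le\rho_*/200$ and equals $\rho$ for
$\rho\ge\rho_*/100$. Let
\[
\Lambda:=\la^N\tilde\rho^\gamma,\qquad\langle k\rangle:=(k^2+\Lambda^2)^{1/2},\qquad
\mathfrak g:=\la^{1/50}\Big(\frac{ds^2}{\tilde\rho^2}+\frac{dk^2}{\langle k\rangle^2}\Big).
\]
The metric $\mathfrak g$ is slowly varying, and its Planck function is
$\hbar=\la^{1/50}/(\tilde\rho\langle k\rangle)\lesssim\la^{-12/25}$. It is also
temperate, uniformly in $\la$ and $t$. Indeed, if $\tilde\rho$ or $\langle k\rangle$ take
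incomparable values at two points, then the distance of these points in the dual metric is
at least $\la^{1/3}$ and at least $\la^{-C}|k-k'|$, while the ratios of those values are at
most $\la^C(1+|k-k'|)$.

We use the following facts on the classes $S(W)=S(W,\mathfrak g)$ of matrix symbols
\cite[Theorems 18.5.4, 18.6.3, 18.6.14]{Ho}. If $a\in S(W)$ and $b\in S(W')$, then
$\Op(a)\Op(b)$ has symbol $ab+\frac1{2i}(\partial_ka\,\partial_sb-\partial_sa\,\partial_kb)$
modulo $S(\hbar^2WW')$, and the expansion continues to all orders. Symbols in $S(1)$ give
bounded operators on $L^2$, and non-negative symbols in $S(1/\hbar)$ give operators bounded
below. A fixed partition of unity transfers these facts to sums of scalar operators on
$\Gamma$ and operators coupling $I_1$ with $I_2$. For large $\la$ and the weights used below,
$\Op(W^{1/2})$ is invertible, and
\[
\|u\|_W:=\|\Op(W^{1/2})u\|
\]
controls $\|\Op(a)u\|$ for $a\in S(W^{1/2})$. Here $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$
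refer to $L^2(\Gamma\times(-T_1,0))$.

Let $\theta':=2N\theta=1/5000$, and define the nested cutoffs
\[
\pi_i:=\chi\Big(\frac{\rho_*}{4^i\rho}\Big)\chi\Big(\frac{k}{4^i\la^{\theta'}\Lambda}\Big)
\chi\Big(\frac\Lambda{4^i\la^{\theta'}k}\Big)\in S(1)\qquad(i=0,1,2).
\]
Let $\cP$ be obtained from $\cN'(V)$ by dropping the integral operator in Lemma \ref{L.lin}
and multiplying the symbols by $\pi_2$. Its symbol is in
$S(\langle k\rangle\tilde\rho^{1-\nu}\log\la)$. Finally, for an even integer $K\ge2$ let
\[
\cL:=\partial_t+\cP,\qquad E:=\Op(1-\pi_1),\qquad J:=\Op\big((\Lambda/\langle k\rangle)^K\big).
\]

\begin{lemma}\label{L.apriori}
There is $C$ such that if $T_1$ is small, then for each $K$, all $\la$ large enough depending
on $K$ and $T_1$, and all $u\in C_c^\infty(\Gamma\times(-T_1,0))$,
\[
\|Ju\|\le\la^{C+CKT_1^\kappa}\big(\|J\cL^*u\|+\|JEu\|\big).
\]
\end{lemma}

\begin{proof}
Implicit constants may depend on $K$, but constants named $C$ or $C_1$ do not. Let
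$\mathcal F:=\|J\cL^*u\|+\|JEu\|$.

\smallskip\noindent{\bf Step 1: Positive commutators.} Suppose that $M$ is a Hermitian symbol
and that $\partial_t\Op(M)+\Op(M)\cP^*+\cP\Op(M)$ has symbol $H\in S(\la^{1/25}W)$ modulo
$S(\la^{-1/4}W)$. Suppose also that $H\gtrsim W$ on $\{\pi<1\}$, where $0\le\pi\in S(1)$. Then
$H+\la^{1/20}W\pi\gtrsim W$ everywhere. Integrating the time derivative of the quadratic form
of $\Op(M)$ at $u$, and using the sharp G\aa rding inequality quoted above, we obtain
\begin{equation}\label{pc}
\|u\|_W^2\lesssim|\langle\Op(M)\cL^*u,u\rangle|+\la^{1/20}|\langle\Op(W)\Op(\pi)u,u\rangle| .
\end{equation}
If $M\in S(\tilde\rho^\nu W)$, then the first order terms of the expansion belong to
$S(\la^{1/25}W)$, and the remainder belongs to $S(\la^{-1/4}W)$. So only the terms of order
zero and one need to be computed.

\smallskip\noindent{\bf Step 2: The neck is controlled by the rest of the curve.} Let $x_0>0$
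be small. Let $\chi_{out}:=1-\chi(2x/x_0)$ on the arcs and $\chi_{out}:=1$ elsewhere. We claim
that
\begin{equation}\label{neck}
\|Ju\|\le\la^C\big(\mathcal F+\|J\chi_{out}u\|\big).
\end{equation}
With $X$ from Lemma \ref{L.escape} and a small $\delta=\delta(K)$, let
\[
\hat X:=(X^2+\delta^2\rho^2)^{1/2},\qquad
Z:=\hat X^\gamma\Big(1+\frac{k^2}{\la^{2N}\hat X^{2\gamma}}\Big)^{-K},\qquad f:=XZ .
\]
We take $W:=\tilde\rho^{\gamma+1-\nu}(\Lambda/\langle k\rangle)^{2K}$,
$\pi:=1-\pi_1+\chi_{out}$, and
\[
M:=\pi_2\,\chi(x/x_0)\,\sigma\big(-f\sigma+k^{-1}Z\,\partial_xX\,\hat M\big)\sigma,
\]
with a bounded Hermitian symbol $\hat M$ to be chosen. The zeroth order term produced by
$f\sigma$ vanishes because $\tilde Q$ is Hermitian. The term with $\hat M$ is smaller by the
factor $(\rho|k|)^{-1}$, so only its zeroth order contribution matters. On $\{\pi<1\}$ the
cutoffs in $M$ and $\cP$ equal $1$, and Lemma \ref{L.lin}(c) gives
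\begin{equation}\label{H}
\sigma H\sigma=\partial_xf\,\partial_k(k\tilde Q)+(f-k\partial_kf)\partial_x\tilde Q
-\partial_tf\,\sigma+iZ\partial_xX\,(\hat M\sigma\tilde Q-\tilde Q\sigma\hat M).
\end{equation}
Define $n\in[1,1+2K]$ by $Z-k\partial_kZ=nZ$. Then also $\hat X\partial_{\hat X}Z=\gamma nZ$.
Since $\partial_tX=-c\,\partial_xX$, the first three terms of \eqref{H}, with $Q$ in place of
$\tilde Q$, add up to $Z\partial_xX$ times
\begin{equation}\label{bracket}
\Big(1+\gamma n\frac{X^2}{\hat X^2}\Big)P+n\frac X{\partial_xX}\partial_xQ
+O(K\delta\rho^{1-\nu}\varpi).
\end{equation}
If $|X|\ge\delta\rho$, then up to the error, this is $n$ times the first matrix in Lemma
\ref{L.escape}. If $|X|\le\delta\rho$, then the middle term joins the error, and we get a
multiple of the second matrix in that lemma. So for small $\delta$, the matrix
\eqref{bracket} is positive on neutral eigenvectors of $\sigma Q$, and it is positive definite
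for $\hat k\ge k_1$. It is $\rho^{1-\nu}$ times a continuous function of
$(\vartheta,\hat k,n)$. Lemma \ref{L.alg} now provides a smooth $\hat M(\vartheta,\hat k,n)$,
vanishing for $\hat k\ge k_1+1$, for which \eqref{H} with $Q$ in place of $\tilde Q$ is
$\gtrsim W$.

It remains to pass from $Q$ to $\tilde Q$, using Lemma \ref{L.lin}(c). On the part of
${\rm supp}\,\pi_1$ where $\hat k\le k_1+1$, we have $\rho\to0$ uniformly as $\la\to\infty$, so
the change is negligible. Where $\hat k\ge k_1+1$, the matrices from Lemma \ref{L.escape}
change by at most $C\rho^{1-\nu+\kappa}\varpi$. This is less than a quarter of their lower
bound if $x_0$ and $T_1$ are small, independently of $K$. Hence \eqref{pc} applies. Its
left-hand side is at least $\la^{-C}\|Ju\|^2$, and its right-hand side is at most
$\la^C\|Ju\|(\mathcal F+\|J\chi_{out}u\|)$. This proves \eqref{neck}.

\smallskip\noindent{\bf Step 3: The rest of the curve is controlled by the past.} Let
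$t_*:=|t|+\rho_*$ and $d:=|t|+\tilde\rho^\nu(\log\la)^{-2}$. We now take $\pi:=1-\pi_1$ and
the scalar symbols
\[
M:=-\la^{C_1Kt_*^\kappa}d^{N_1}\Big(1+\frac{k^2}{\la^{2N}d^{2\gamma/\nu}}\Big)^{-K},\qquad
W:=|M|\,(d^{-1}+t_*^{\kappa-1}).
\]
We apply Step 1 with $\cP$ replaced by its scalar part. On $\{\pi<1\}$ we then have
\[
H\ge\partial_tM-|\partial_k\fp\,\partial_sM|-|\partial_s\fp\,\partial_kM|-2|\fp_0M| .
\]
By Lemma \ref{L.lin}(b), $-\partial_td-|\partial_k\fp\,\partial_sd|\ge\frac12$ for large $\la$.
Also $\partial_d|M|\ge N_1|M|/d$ and $|k\partial_kM|\le2K|M|$. Therefore
\[
\frac H{|M|}\ge\frac{N_1}{2d}+C_1K\kappa\,t_*^{\kappa-1}\log\la
-CK\rho^{-\nu}(1+\rho^\kappa\varpi).
\]
We have $d\le C\rho^\nu$. If $\beta=1$, then also $\nu=1$, $t_*\le C\rho$, and
$\varpi\le C\log\la$. So $H\gtrsim W$ if $C_1$ is a large constant and $N_1$ is large
depending on $K$.

The coupling part $\cP_c$ of $\cP$ adds the term $|\langle\Op(M)\cP_c^*u,u\rangle|$ to
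\eqref{pc}. Where $\rho\ge\la^{-1/(\gamma+p)}$, we have $\hat k\ge\la^{1/2}$ on
${\rm supp}\,\pi_2$, so the symbol of $\cP_c$ is $O(\la^{-\infty})$. Elsewhere $d^{N_1}$ is as
small a power of $\la$ as we wish, if $N_1$ is large. Finally, $d\gtrsim(\log\la)^{-2}$ on
${\rm supp}\,\chi_{out}$. So for any given $C_2$ we can choose $N_1$ such that for large $\la$,
\[
\|J\chi_{out}u\|^2\le\la\|u\|_W^2\le\la^{C+CKT_1^\kappa}\mathcal F\|Ju\|+\la^{-C_2}\|Ju\|^2 .
\]
Together with \eqref{neck}, this proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{P.lin}}

Implicit constants may now depend on $m$ and on the number $j$ of derivatives, but the
exponents $C$ do not. Let $\iota_R:=\chi(R/\rho)$, which is $1$ for $\rho\ge R$ and $0$ for
$\rho\le R/2$. We will first find $v,e^\pm$ with $Lv=g+e^-+e^+$ and
\begin{equation}\label{raw}
\tn v_{\la^{(2)},j}+\|e^-\|_{\la^{(-2)},j}\lesssim\la^{\theta m/4}\quad(j\ge0),\qquad
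\|e^+\|_0\lesssim\la^{-15m}.
\end{equation}
As $L$ is real, we can allow complex functions and take real parts at the end.

\smallskip\noindent{\bf Step 1: The region $\rho\le\rho_\la$.} Here $\ell_\la\asymp\rho/\la$.
Extending sources by zero for $t<-T$, let
\[
g_0:=(1-\iota_{\rho_\la})g,\qquad v_i:=(1-\iota_{2\rho_\la})R_0g_i,\qquad
g_{i+1}:=-(1-\iota_{\rho_\la})\cR'(V)v_i .
\]
Assume $\|g_i\|_{\la,j}\lesssim\la^{-i}$ for all $j$. Lemma \ref{L.R0} and Sobolev embedding on
the sets $\{\rho\asymp R\}\subseteq\Hm$ give $\tn{v_i}_{\la,j}\lesssim\la^{2-i}$. So
$\la^{i-5}v_i$ is $\rho/\la$-admissible up to constants, and Lemma \ref{L.R} yields
$\|g_{i+1}\|_{\la,j}\lesssim\la^{5-i}\rho_\la^\kappa=\la^{-i-1}$. Moreover, $Lv_i-g_i+g_{i+1}$ is
supported in $\{\rho\ge\rho_\la/2\}$ and has norms $O(\la^5)$. We sum over $i<20m$ and include
$-g_{20m}$ in $e^+$. It remains to treat a source $g$ with
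\[
{\rm supp}\,g\subseteq\{\rho\ge\rho_\la/2\},\qquad\|g\|_{\la,j}\lesssim\la^5 .
\]
If $T$ is small depending on $\la$ and $m$, we just take $v:=\int_{-T}^tg\,dt'$. Then
$\|Lv-g\|_0=\|\cN'(V)v\|_0\le C(\la,m)T^{1/2}$, so \eqref{raw} holds with $e^-=0$.

\smallskip\noindent{\bf Step 2: The region $\rho\ge\rho_\la/2$, for general $T$.} Let
$K:=10^5m$, so that $\theta'K=20m$. On the support of $g$ we have $\ell_\la\asymp1/\Lambda$,
hence $\|J^{-1}g\|\lesssim\la^C$. Lemma \ref{L.apriori} bounds $|\langle g,u\rangle|$ in terms of
$\|J\cL^*u\|+\|JEu\|$. The Hahn--Banach theorem thus gives $y$ and $f$ with
\begin{equation}\label{HB}
\cL y+Ef=g,\qquad\|J^{-1}y\|+\|J^{-1}f\|+\|J^{-1}\partial_ty\|\lesssim
\Xi:=\la^{C+CKT_1^\kappa},
\end{equation}
where the bound on $\partial_ty$ follows from the equation. We will increase $C$ in $\Xi$ a few
more times. If $T_1$ is small and $m$ is large, then $\Xi\le\la^{\theta m/4}$. This is the last
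restriction on $T_1$, and it is independent of $m$.

Let $v:=\iota_{\rho_*/4}\Op(\pi_0)y$. Each $s$-derivative of $v$ or $\partial_tv$ costs at most
$\la^{\theta'}\Lambda\lesssim1/\ell_{\la^{(2)}}$. On the support of $v$, all the weights are
bounded by fixed powers of $\la$. So $\tn v_{\la^{(2)},j}\lesssim\Xi$, by Sobolev embedding on
$\Gamma\times(-T_1,0)$. We split $e:=Lv-g$ as $e^-+e^+$, where
\[
e^-:=(1-\iota_{8\rho_*})e+\iota_{8\rho_*}S\iota_{4\rho_*}e,\qquad
e^+:=\iota_{8\rho_*}(1-S)\iota_{4\rho_*}e,\qquad
S:=\Op\Big(\chi\Big(\frac{\la^{\theta'}k}{4\Lambda}\Big)\Big).
\]
In the first term of $e^-$ we have $e=Lv$. We estimate it by Lemma \ref{L.R} with
$1/\ell=\la^{1/200}/\rho+\la^{N+\theta'}\rho^\gamma$, noting that $\rho/\ell\le\la^{2/3}$ for
$\rho\le8\rho_*$. In the second term, each derivative costs at most
$\la^{-\theta'}\Lambda\le1/\ell_{\la^{(-2)}}$. Hence $\|e^-\|_{\la^{(-2)},j}\lesssim\Xi$.

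To estimate $e^+$, note that $Lv-\cL v=O(\la^{-\infty})$ in $L^2(\{\rho\ge\rho_*\})$. Indeed, on
${\rm supp}\,\pi_0$, both $|k|$ and its distance from the frequencies removed by $\pi_2$ exceed
$\la^{1/3}/\rho$. The kernel and the symbols in Lemma \ref{L.lin} are smooth in space on the scale
$\rho\la^{-1/200}$, so the claim follows by repeated integration by parts. By \eqref{HB} we can
therefore replace $e$ by $\cL(v-y)-Ef$ in $e^+$. Up to $O(\la^{-\infty})$, this expression is
obtained from $y$, $\partial_ty$, and $f$ by operators whose symbols are supported in
${\rm supp}(1-\pi_0)$. That set meets the support of the symbol of $(1-S)\iota_{4\rho_*}$ only
where $|k|\ge\la^{\theta'}\Lambda$, and there the symbol of $J$ is at most $\la^{-20m}$. Hence
$\|e^+\|_0\lesssim\Xi\la^{-20m}$, and \eqref{raw} is proved.

\smallskip\noindent{\bf Step 3: Uniform constants.} Replace $v$ by $\cS_{\la^{(3)}}v$ and $e^-$ by
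$\cS_{\la^{(-1)}}e^-$, and redefine $e^+:=Lv-g-e^-$. For large $\la$, the first two claimed bounds
follow from \eqref{smooth} and \eqref{raw}. The second part of \eqref{smooth} and Lemma \ref{L.R}
show that the new $e^+$ satisfies $\|e^+\|_0\le\la^{-10m}$. From \eqref{crude} we get
$\|e^+\|_{\la^{(3)},j}\le b_j\la^m$ for all $j$. Since
$\ell_{\la^{(4)}}\le\la^{-\theta}\ell_{\la^{(3)}}$, this gives the third claimed bound for
$j\ge2m/\theta$. For the finitely many remaining $j$, interpolation between $0$ and $2j$
derivatives gives $\|e^+\|_{\la^{(3)},j}\lesssim\la^{-4m}$, which suffices for large $\la$. \qed

\section{Proofs of Theorem \ref{T.main} and Corollary \ref{C.main}}\label{S.proof}

We will solve \eqref{eqv} by a series $\sum v_n$, whose $n$-th term removes the errors that the
other terms leave at frequency level $\la_n$. These errors pass both up and down in $n$, so we
find all the terms at once. For this we use the Kakutani--Fan theorem \cite{Fa}: a set-valued
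self-map of a non-empty compact convex subset of a Hausdorff locally convex space has a fixed
point if its graph is closed and its values are non-empty and convex.

\begin{proof}[Proof of Theorem \ref{T.main}]
The interval \eqref{prange} is non-empty because $(3\beta-1)(2-\beta)>0$.

\smallskip\noindent{\bf Step 1: Setup.} Fix $n_0$ with $10\theta\le(1+\theta)^{-n_0}\le20\theta$.
We choose a large integer $m_0$, then a large $\la_0\ge\la(m_0)$, and finally a small $T$. Let
$\la_n:=\la_0^{(1+\theta)^n}$. Pick integers $m_n\to\infty$ with $m_n\le m_{n+1}\le m_n+1$ which
grow so slowly that $\la_n\ge\la(m_n)$, and let $\varepsilon_n:=\la_n^{-m_n}$. Let $\mathcal K$ be
the set of sequences $(v_n,e_n^-,e_n^+)_{n\ge0}$ such that $e_0^-=0$ and, for all $j$,
\[
\tn{v_n}_{\la_{n+3},j}\le a_j\varepsilon_n^{1-\theta/2},\qquad
\|e_n^-\|_{\la_{n-1},j}\le b_j\varepsilon_n^{1-\theta/2},\qquad
\|e_n^+\|_{\la_{n+4},j}\le b_j\varepsilon_n^2 .
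\]
It is convex, and compact in the product of the weak $L^2$ topologies. Convergence in
$\mathcal K$ implies uniform convergence of each $\partial_s^jv_n$ on compact subsets of
$\Gamma\times[-T,0)$, by the Arzel\`a--Ascoli theorem.

For a point of $\mathcal K$ let $V_n:=\sum_{i\le n}v_i$, where all terms with negative indices are
zero. Let $\delta_n:=\varepsilon_n^{1-\theta}$. Since $(\rho/\ell_{\la_{n+3}})^3\le\la_n^{4N}$ and
$m_0$ is large, $v_n/\delta_n$ is $\ell_{\la_{n+3}}$-admissible. As $\sum\delta_n\le1$, so is $V_n$.
By the choice of $n_0$ and $\theta$, it follows that $V_{n-n_0}$ is
$\rho\la_n^{-1/200}$-admissible. Define
\begin{align*}
\mathcal E_n&:=\cN(V_n)-\cN(V_{n-1})-\cN'(V_{n-n_0})v_n,\\
g_n&:=-e^-_{n+1}-e^+_{n-4}-\mathcal E_{n-4}\quad(n\ge1),\qquad g_0:=-e_1^--\cN(0).
\end{align*}

\noindent{\bf Step 2: The sources are small.} We claim that
\begin{equation}\label{gn}
\|g_n\|_{\la_n,j}\le b_j\varepsilon_n\qquad\text{for all }n,j.
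\end{equation}
We have $\varepsilon_{n+1}^{1-\theta/2}\le\varepsilon_n/3$ and
$\varepsilon_n^2\le\varepsilon_{n+4}/3$, which takes care of the terms $e^\pm$. Next,
\[
\mathcal E_n=\int_0^1\big[\cR'(V_{n-1}+\tau v_n)-\cR'(V_{n-n_0})\big]v_n\,d\tau .
\]
The bound on $\cR''$ in Lemma \ref{L.R} gives
\[
\|\mathcal E_n\|_{\la_{n+4},j}\le b_j\delta_n\sum_{n-n_0<i\le n}\delta_i
\le b_jn_0\,\la_n^{-(1-\theta)(m_n+10\theta(m_n-n_0))}\le\frac{b_j\varepsilon_{n+4}}3,
\]
because $(1-\theta)(1+10\theta)>(1+\theta)^4$ and $m_0$ is large. Finally, $\cN(0)=\cR(0)$
satisfies the pointwise bounds of Lemma \ref{L.R}. Hence
$\|\cN(0)\|_{\la_0,j}\le b_j\varepsilon_0/3$ for all $j$ if $T$ is small. This proves \eqref{gn}.

\smallskip\noindent{\bf Step 3: The fixed point.} To a point of $\mathcal K$ we assign the set of
all $(\tilde v_n,\tilde e_n^-,\tilde e_n^+)_{n\ge0}\in\mathcal K$ such that
\[
\partial_t\tilde v_n+\cN'(V_{n-n_0})\tilde v_n=g_n+\tilde e_n^-+\tilde e_n^+\qquad(n\ge0).
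\]
This set is convex. It is non-empty by Proposition \ref{P.lin} applied to $g_n/\varepsilon_n$, where
for $n=0$ we use the last claim of that proposition. The graph of the map is closed, since the
convergence noted in Step 1 lets us pass to the limit in each equation in the sense of
distributions. So there is a fixed point. Summing its equations up to $n$ gives
\[
\partial_tV_n+\cN(V_n)=-e^-_{n+1}+\sum_{n-4<i\le n}(e_i^++\mathcal E_i),
\]
and the right-hand side tends to $0$ in $L^2$. Because $m_n\to\infty$, the series $V:=\sum v_n$
converges with all its $s$-derivatives for $t<0$, and
\begin{equation}\label{final}
|\partial_s^jV|\le C_j\rho^{p+\kappa-j}\qquad(j\ge0),
\end{equation}
with $C_j=\eps_*$ for $j\le3$. Thus $V$ solves \eqref{eqv} on $[-T,0)$, and the equation shows that
it is also smooth in $t$.

\smallskip\noindent{\bf Step 4: The splash.} For $t<0$, the curve $z=z^0+Ve$ is smooth, regular,
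simple, and contained in the open upper half-plane. Translate it horizontally by
$\int_0^tu_0\,dt'$, recalling that $u_0$ is bounded. The resulting curve satisfies
\eqref{contour}, and by odd symmetry so does its mirror image. From \eqref{final} we get
\[
|\partial_s^jz|\le C_j(1+\rho^{p-j})\quad(j\ge0),\qquad|\partial_sz|\gtrsim1 .
\]
As $\rho\gtrsim|x|$, the curves and their constant speed parametrizations are bounded in $C^q$ for
each $q<p$, and in $H^n$ for $n<p+\frac12$. They converge as $t\nearrow0$ because $\partial_tz$ is
bounded. On the arcs we have
\[
y_1\asymp y_2-y_1\asymp(|x|+|t|^{1/\nu})^p,
\]
while the caps stay away from the axis. So the distance of the patches is comparable to
$|t|^{p/\nu}$, and at $t=0$ they meet at one point. A shift of time by $T$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C.main}]
In Theorem \ref{T.main} we can take any $p>1$ if $\alpha=\frac12$, and some $p>2$ if
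$\alpha>\frac14$. If $\alpha\le\frac14$, then a bound in $C^2$ implies one in
$C^{1,2\alpha/(1-2\alpha)}$, and the theorem of \cite{JZ1} quoted in the introduction excludes a
touch.
\end{proof}

\end{document}
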